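# Asymptotic completeness, the $N$-body case with critically integrable potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove asymptotic completeness for any number of quantum particles in dimension $d\ge3$ whose pair-potentials are relatively compact and belong to $L^{d/2}$ with a logarithmic weight. The potentials need not be small, smooth or pointwise decaying, and nothing is assumed about eigenvalues or resonances of subsystems. The proof rests on an endpoint Strichartz estimate in each particle coordinate, with a polylogarithmic loss. It holds on every bounded energy range, thresholds and embedded eigenvalues included. No Mourre estimate is used.

## 1. Introduction

Sigal and Soffer [SS] proved asymptotic completeness for $N$ particles with pair-potentials of size $O(|y|^{-\mu})$, $\mu>1$. Graf [Gr] and Yafaev [Ya] gave geometric proofs, and Dereziński [De] reached $\mu>\sqrt3-1$. For the latter class Skibsted [Sk1] built a stationary theory at non-threshold energies on a family of Kato smoothness bounds; see also [Sk2, Sk3].

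These works share two restrictions. The potentials must decay at a rate which is uniform over all directions, and the smoothness bounds come from a Mourre estimate, so they say nothing at thresholds. (For two-cluster thresholds see [SW].)

Neither restriction is present in perturbation theory. Following Kato [Ka], Iorio and O'Carroll [IO] proved completeness for potentials that are small in $L^{d/2-\epsilon}\cap L^{d/2+\epsilon}$, and Hong [Ho] proved mixed-norm Strichartz estimates for small potentials. Smallness excludes bound clusters and leaves only one channel. The problem of removing it from the Strichartz estimates is raised in [Zh]. For two particles, integrability alone gives completeness at any coupling [IS], but we know of no such result for $N\ge3$.

We remove the smallness assumption for all $N$, at the price of logarithms. Let

$$\widetilde H=-\sum_{j=1}^N\frac1{2m_j}\Delta_{x_j}+\sum_{i<j}V_{ij}(x_i-x_j)\quad\text{on }L^2(\mathbb R^{dN}),\qquad d\ge3,$$

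and let $H$ be the operator with the center of mass removed. Assume that the $V_{ij}$ are real and that

$$V_{ij}(1-\Delta)^{-1}\text{ is compact},\qquad \log^{10N}(\mathrm e+|y|)\,V_{ij}(y)\in L^{d/2}(\mathbb R^d).\tag{1.1}$$

**Theorem 1.1.** *Under (1.1) the channel wave operators of $H$ exist, and their ranges span the orthogonal complement of the eigenvectors of $H$. In particular $H$ has no singular continuous spectrum.*

Our second result says that each particle disperses almost as a free one, whatever clusters it forms. To our knowledge it is new even for potentials in $C_c^\infty$.

**Theorem 1.2.** *Assume (1.1) and let $E>0$. For all $j$, all $\tau\ge2$ and all $\psi\in\operatorname{ran}1_{[-E,E]}(\widetilde H)$,*

$$\|\mathrm e^{-\mathrm it\widetilde H}\psi\|_{L^2_t([0,\tau];\,L^{2d/(d-2)}_{x_j}L^2)}\le C(\log\tau)^{5N}\|\psi\|,$$

*where the innermost norm is taken in the other particle coordinates. Moreover, for all $\lambda\in[-E,E]$, all $j,k$ and all $W,W'\in L^d(\mathbb R^d)$,*

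$$\|W(x_j)(\widetilde H-\lambda\mp\mathrm i/\tau)^{-1}W'(x_k)\|\le C(\log\tau)^{10N}\|W\|_d\|W'\|_d .$$

The proof is motivated by a classical picture. Let $r$ be a convex measure of the size of the system, adapted to the collision planes as in [Gr, De]. Its time derivative $B$ increases along orbits, and a change of cluster structure at speed $v$ raises $B$ by an amount comparable to $v$. Only boundedly many changes should therefore occur for each dyadic size and speed. The actual argument has three parts.

1. Commuting with $\arctan(B/v)$ for all $v$ allows us to replace the Hamiltonian by a sub-Hamiltonian where the system is large. This step is independent of the potentials as long as their range is small compared to the size of the system.
2. Where the system is small, its center of mass supplies the dispersion.
3. The tails of the potentials are restored by induction on the time scale.

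Functions of $B$ are a familiar tool, see [SS, AIIS, Sk1]. Here they are used at arbitrarily small speeds, where no Mourre estimate holds. The passage from local smoothing to Strichartz estimates is in the spirit of [ST]. Once the tails are known to be Kato smooth, we run Graf's argument. The remaining states, those of zero asymptotic velocity, are treated by a time-averaged virial argument related to the proofs of the Mourre estimate in [PSS, FH].

Section 2 states a more general version of Theorem 1.1. Sections 3 and 4 contain the geometry and the commutator calculus. Theorem 1.2 is proven in Section 5, and completeness in Sections 6 and 7.

### 1.1. A principal example, three dimensions

For $d=3$ the compactness in (1.1) holds if $V_{ij}\in L^2$. Let $\chi$ denote a bounded compactly supported function. Theorem 1.1 then covers arbitrary multiples of

$$\langle y_1\rangle^{-7/10}\chi(y_2,y_3)\qquad\text{and}\qquad\sum_n n^{-3/4}\chi(y-y^{(n)}),$$

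where the points $y^{(n)}$ are $1$-separated and $|y^{(n)}|\le\exp(n^\sigma)$ for large $n$, with $\sigma<1/(120N)$. The first potential decays along a line more slowly than $|y|^{1-\sqrt3}$. The second need not decay at any power rate.

We do not know whether the logarithms can be omitted. Long-range tails and dimensions $d\le2$ are not treated.

## 2. Preliminaries and a main result

### 2.1. $N$-body Hamiltonians and notation

Give $\mathbf X=\mathbb R^{dN}$ the metric $\sum2m_j|x_j|^2$, so that the kinetic energy is $p^2$, $p=-\mathrm i\nabla$. For cluster decompositions we write $e\le a$ if $e$ is finer than $a$. The extreme ones are $a_{\min}$ and $a_{\max}$, and $n_a=N-\#a$.

Let $\mathbf X_a$ be the subspace where the particles in each cluster of $a$ coincide, and let $\mathbf X^a=\mathbf X_a^\perp$. We write $x=x^a+x_a=\pi^ax+\pi_ax$. The center of mass is kept, so $\mathbf X_{a_{\max}}\cong\mathbb R^d$. The letter $b$ always denotes a pair, and we identify $\mathbf X^b$ with $\mathbb R^d$. We have

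$$\mathbf X^a=\sum_{b\le a}\mathbf X^b,\qquad\qquad \pi^b\mathbf X_a=\mathbf X^b\ \text{ if }b\not\le a.\tag{2.1}$$

Put $\mathcal L(\rho)=\log(\mathrm e+\rho)$. Inner products are linear in the second entry. We assume the following throughout.

**Condition 2.1.** There is $\theta\in[1,2]$ such that each $V_b$ is real, $V_b(1-\Delta)^{-1}$ is compact, and

$$|V_b(y)|\le\mathcal L(|y|)^{-10N}\big(C\langle y\rangle^{-\theta}+\langle y\rangle^{\theta-2}U_b(y)\big),\qquad 0\le U_b\in L^{d/2}.$$

The case $\theta=2$ contains (1.1). The case $\theta=1$ contains the usual short-range class $|V_b|\le C\langle y\rangle^{-1-\epsilon}$. We set $\kappa=1-\theta/2$.

### 2.2. Channels and completeness

Let $H^a=(p^a)^2+\sum_{b\le a}V_b$ on $L^2(\mathbf X^a)$, with $H^{a_{\min}}=0$ on $\mathbb C$. The thresholds of $H^a$ are the eigenvalues of the operators $H^e$, $e<a$. A channel of $H^a$ is a triple $\alpha=(e,\lambda^\alpha,u^\alpha)$, where $e<a$ and $u^\alpha$ belongs to a fixed maximal orthonormal system of eigenvectors of $H^e$, with eigenvalue $\lambda^\alpha$. Its wave operators are

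$$\Omega^\pm_\alpha\varphi=\lim_{t\to\pm\infty}\mathrm e^{\mathrm itH^a}\big(u^\alpha\otimes\mathrm e^{-\mathrm it(p_e^2+\lambda^\alpha)}\varphi\big),\qquad\varphi\in L^2(\mathbf X_e\cap\mathbf X^a).$$

**Theorem 2.2.** *For every $a$ these wave operators exist, and*

$$L^2(\mathbf X^a)=\mathcal H_{\rm pp}(H^a)\oplus\bigoplus_\alpha\operatorname{ran}\Omega^\pm_\alpha .$$

*The thresholds of $H^a$ form a closed countable set. The eigenvalues of $H^a$, counted with multiplicity, can accumulate only at thresholds.*

Theorem 1.1 follows by taking $a=a_{\max}$ and $\theta=2$.

## 3. Graf–Dereziński type constructions

Fix $a\ne a_{\min}$. In this section $z\in\mathbf X^a$, all decompositions and pairs are $\le a$, and $\nabla^b=\pi^b\nabla$. The construction below is a variant of those in [Gr, De, DG]. We include it because we need property v) and the dependence on $K$.

**Lemma 3.1.** *There are smooth functions $q_e\ge0$ with bounded derivatives and $\sum_eq_e=1$, and for each $K\ge1$ a smooth convex function $r$ tending to infinity, with the following properties. Here $h=\nabla^2r$, and the constants do not depend on $K$.*

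*i) On $\operatorname{supp}q_e$ we have $|z^e|\le C_1$, and $|z^b|\ge1$ for $b\not\le e$.*

*ii) $\nabla^bq_e=\nabla^br=0$ for $|z^b|<1$.*

*iii) $|\nabla r\cdot\xi|^2\le\sum_eq_e|\xi_e|^2$ and $h\ge cK^2(K+|z|)^{-3}\sum_eq_e\pi_e$.*

*iv) $|\partial^\beta r|\le C_\beta(K+|z|)^{-1}$ for $|\beta|\ge2$. If $K=1$, then $r-z\cdot\nabla r$ and $z\cdot hz$ are bounded.*

*v) $\pm\partial_jh\le C\mathcal L(R)^2h+CR^{-2}$ for all $R\ge1$.*

*Proof.* Let $\nu_e=\Gamma^{n_e}$ with $\Gamma$ large, and put

$$m(z)=\max_e\,(K^2+\nu_e+|z_e|^2)^{1/2}.$$

Let $Z_e$ be the set where $e$ is the only maximizer. These sets partition $\mathbf X^a$ up to a null set.

A maximizer $e$ maximizes $\nu_e-|z^e|^2$. Comparison with $a_{\min}$ gives $|z^e|^2\le\nu_e$. Suppose that $b\not\le e$ and $|z^b|\le2$, and let $f=e\vee b$. By (2.1), $|z^f|^2\le C_0(|z^e|^2+|z^b|^2)\le5C_0\nu_e$. For $\Gamma>5C_0+1$ this gives $\nu_f-|z^f|^2>\nu_e$, a contradiction. Hence all maximizers on $\{|z^b|\le2\}$ satisfy $e\ge b$, and there $m$ and the functions $1_{Z_e}$ do not depend on $z^b$.

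Let $\eta=c\exp(-(1-|z|^2)^{-1})$ be the standard mollifier on the unit ball. Set $q_e=\eta*1_{Z_e}$ and $r=\eta*m$. Then i) and ii) hold.

On $Z_e$ we have $\nabla m=z_e/m$ and $\nabla^2m\ge K^2m^{-3}\pi_e$. The distributional Hessian of the convex function $m$ is a nonnegative matrix measure. Together with Jensen's inequality this gives iii).

With $m_0=(K^2+|z|^2)^{1/2}$ we have $\nabla m=z/m_0+O(1/m_0)$, which gives the first part of iv). For the second part, note that

$$r-z\cdot\nabla r=\eta*(m-z\cdot\nabla m)-\sum_j(z_j\eta)*\partial_jm .$$

If $K=1$, then $m-z\cdot\nabla m=O(1/m_0)$. So the left side is bounded, and its gradient $-hz$ is $O(1/m_0)$.

Finally $|\nabla\eta|\le2s^2\eta$ with $s=(1-|z|^2)^{-1}$. Separating the cases $s\le3\mathcal L(R)$ and $s>3\mathcal L(R)$, we get

$$|\nabla\eta|\le C\mathcal L(R)^2\eta+CR^{-2}1_{\{|z|\le1\}}.$$

Since $|\nabla m|\le1$, the measure $\nabla^2m$ has uniformly bounded mass on unit balls. This proves v). ∎

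We call $J\in C_c^\infty(\mathbf X^a;\mathbb R)$ *flat* if for every $b$ we have $\nabla^bJ=0$ near $\{z^b=0\}$. We call it *$e$-flat* if in addition its support avoids $\{z^b=0\}$ for all $b\not\le e$. For $K=1$ put $r_\varepsilon=\varepsilon r(\cdot/\varepsilon)$ and $h_\varepsilon=\nabla^2r_\varepsilon$.

**Lemma 3.2.** *1) For compact $\Sigma\subset\mathbf X^a\setminus\{0\}$ there are $e$-flat functions $J_e\ge0$, $e<a$, whose sum is $1$ on $\Sigma$. If $\Sigma\subset\{z^e=0\}$ and $\Sigma$ avoids $\{z^b=0\}$ for all $b\not\le e$, we can arrange that $J_e=1$ near $\Sigma$.*

*2) If $J$ is flat and $\varepsilon$ is small enough, then on $\operatorname{supp}J$*

$$|\nabla J\cdot\xi|^2+|\xi\cdot\nabla^2J\,\xi|+|\nabla r_\varepsilon\cdot\xi|^2\le C\,\xi\cdot h_\varepsilon\xi .$$

*Proof.* For 1) take $J_e=q_e(\cdot/\varepsilon)\chi(r)$ with $\varepsilon$ small, where $0\le\chi\in C_c^\infty(\mathbb R)$ equals $1$ near $r(\Sigma)$. The claims follow from Lemma 3.1 i) and ii).

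For 2), flatness and Lemma 3.1 i) show that $\nabla J=\pi_e\nabla J$ near $\operatorname{supp}q_e(\cdot/\varepsilon)$ if $\varepsilon$ is small. Hence $\nabla^2J=\pi_e\nabla^2J\,\pi_e$ there. The left side is thus at most $C\sum_eq_e(z/\varepsilon)|\xi_e|^2$, and Lemma 3.1 iii) applies. ∎

## 4. Calculus considerations

### 4.1. Smoothness constants

An operator $T=p^2+\sum_{b\le a}V_b'(x^b)$ on $L^2(\mathbf X)$ is said to be *of type $a$* if the $V_b'$ are real and $|V'_b|\le|V_b|$. It has *range $\rho$* if all $V_b'$ vanish for $|x^b|>\rho$. All constants will be uniform in such $T$.

Fix $E>0$. On $L^2(\mathbb R_t\times\mathbf X)$ let $D_t=-\mathrm i\partial_t$ and $\Pi=1_{[-E,E]}(D_t)$. We work on $\mathcal K=\operatorname{ran}\Pi$ with

$$P=T+D_t,\qquad F_s=F_s(T)=1_{[-1/s,1/s]}(P).$$

Thus $P$ is the direct integral of $T-\lambda$ over $|\lambda|\le E$. Sobolev norms refer to $x$ only. The potentials are infinitesimally $p^2$-bounded, so $\langle p\rangle\langle P\rangle^{-1/2}$ is uniformly bounded.

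A function $w(t,x)$ is regarded as an operator from $\mathcal K$ to $L^2(\mathbb R\times\mathbf X)$, so that $w^*=\Pi\bar w$. For $\tau\ge1$ define

$$S_\tau(w,T)=\|w\langle p\rangle^{-1}\|+\sup_{1\le s\le\tau}s^{1/2}\|wF_s\|.$$

This quantity is subadditive in $w$ and increasing in $|w|$ and $\tau$. Directly from the definition,

$$S_\tau\le(\tau/\sigma)^{1/2}S_\sigma\quad(\sigma\le\tau),\qquad S_1\le C\|w\langle p\rangle^{-1}\|,\qquad S_\tau\le2\tau^{1/2}\sup|w|.\tag{4.1}$$

It controls Kato smoothness on intervals of length $\tau$. Indeed, take $\phi\in\mathcal S(\mathbb R)$ with Fourier support in $[-1,1]$ and $|\phi|\ge1$ on $[0,1]$. If $\psi\in\operatorname{ran}1_{[1-E,E-1]}(T)$, then $\phi((t-t_0)/\tau)\mathrm e^{-\mathrm itT}\psi$ lies in $\operatorname{ran}F_\tau$. Hence

$$\int_{t_0}^{t_0+\tau}\|w(t,\cdot)\,\mathrm e^{-\mathrm itT}\psi\|^2\,\mathrm dt\le CS_\tau(w,T)^2\|\psi\|^2.\tag{4.2}$$

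Given $\tau$, let $s_j=2^{-j}\tau$ for $0\le j\le n$, where $1\le s_n<2$.

**Lemma 4.1.** *Write $S(w)=S_\tau(w,T)$ and $\mathcal R=(P\mp\mathrm i/\tau)^{-1}$.*

*1) $\|w\mathcal Rf\|\le CS(w)\big(\|f\|_{H^{-1}}+\sum_js_j^{1/2}\|F_{s_j}f\|\big)$.*

*2) $\|w\mathcal R\|\le C\tau^{1/2}S(w)$ and $\|w_1\mathcal Rw_2^*\|\le C\mathcal L(\tau)S(w_1)S(w_2)$.*

*3) There is $c_0>0$ with the following property. Let $T'$ be another operator of type $a$, with $|T'-T|\le g(x)^2$ and $\mathcal L(\tau)S(g)^2\le c_0$. Then $S_\tau(w,T')\le CS_\tau(w,T)$ for all $w$.*

*Proof.* Decompose the identity into $F_{s_0}$, the differences $F_{s_j}-F_{s_{j-1}}$, and $1-F_{s_n}$. On the $j$th piece $|\mathcal R|\le2s_j$ and $w$ has norm at most $S(w)s_j^{-1/2}$. On the last piece $\mathcal R$ is bounded from $H^{-1}$ to $H^1$. This proves 1), and 2) follows.

For 3), let $s\le\tau$ and let $u\in\operatorname{ran}F_s(T')$ be normalized. Then $(P-\mathrm i/s)u=f-(T'-T)u$ with $\|f\|\le2/s$. By 2),

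$$\|wu\|\le CS(w)\big(s^{-1/2}+\mathcal L(\tau)S(g)\|gu\|\big).$$

For $w=g$ and small $c_0$ we absorb the last term and get $\|gu\|\le CS(g)s^{-1/2}$. Inserting this proves the claim. ∎

### 4.2. The operator $B$ and a commutator bound

The next estimate is the central one. For $s=s'=R^2$ it improves the trivial bound $O(1/R)$ by almost a full power of $R$.

**Proposition 4.2.** *Let $J$ be flat on $\mathbf X^a$. There are $\delta,C>0$ such that the following holds for all $R\ge1$ and $s,s'\in[1,R^2]$. If $T,T'$ are of type $a$ and range $\delta R$, then for $u\in\operatorname{ran}F_s(T)$ and $\phi\in\operatorname{ran}F_{s'}(T')$,*

$$|\langle\phi,[p^2,J(x^a/R)]u\rangle|\le C\mathcal L(R)^2(ss')^{-1/2}\|\phi\|\|u\|.$$

*Proof.* We may assume that $R$ is large. Dilate $x$ by the factor $R$, and write $P$ for the dilated version of $R^2P$. It has the form $p^2+V+R^2D_t$, with pair-potentials of range $\delta$. In the new variables put

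$$Q_0(u)=\|u\|^2+R^{-2}\|\nabla u\|^2,\qquad\mathcal N(u)^2=Q_0(u)+\|u\|\|Pu\|.$$

Then $\mathcal N(u)^2\le CR^2s^{-1}\|u\|^2$. Define $\mathcal N(\phi)$ in the same way using $T'$. With $Z=\mathrm i[p^2,J]$ we must show that

$$|\langle\phi,Zu\rangle|\le C\mathcal L(R)^2\mathcal N(\phi)\mathcal N(u).\tag{4.3}$$

**I. A form almost preserved by $B$.** Take $\varepsilon$ from Lemma 3.2 2), write $r,h$ for $r_\varepsilon,h_\varepsilon$, and let $\delta<\varepsilon$. The self-adjoint operator

$$B=\nabla r\cdot p+p\cdot\nabla r$$

generates the unitary group induced by the flow of $2\nabla r$. This group acts on $H^1$ and $H^2$ with exponential bounds. It commutes with $V$ by Lemma 3.1 ii). Moreover $\mathrm i[p^2,B]=4p\cdot hp-\Delta^2r$.

On $H^1$ define the Hilbert norm

$$\|f\|_Q^2=Q(f,f)=4\langle\nabla f,h\nabla f\rangle+Q_0(f).$$

Then $\mathrm i[p^2,B]-Q$ is bounded by $CQ_0$. For the matrix $g=4h+R^{-2}$ we have

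$$\mathrm i[B,p\cdot gp]=2p\cdot(\nabla r\cdot\nabla g-hg-gh)p+O(1).$$

By Lemma 3.1 v) this form lies between $-\gamma Q$ and $\gamma Q$, where $\gamma=C\mathcal L(R)^2$. Thus $\|\mathrm e^{\mathrm i\sigma B}\|_Q\le\mathrm e^{\gamma|\sigma|/2}$. For $|v|\ge\gamma$ the resolvent $R_v=(B-\mathrm iv)^{-1}$ therefore preserves $H^2$ and satisfies

$$\|R_v\|_Q\le2/|v|.\tag{4.4}$$

The same bound holds for $Q_0$. By polarization, the form $D(f,f')=Q(Bf,f')-Q(f,Bf')$ obeys $|D(f,f')|\le\gamma\|f\|_Q\|f'\|_Q$.

**II. The positive commutator.** Put $v_0=400\gamma\log R$. We claim that

$$v\|R_vu\|_Q^2\le C\mathcal N(u)^2\qquad\text{for }v_0\le v\le R^2.\tag{4.5}$$

Since $V$ and $D_t$ commute with $R_\sigma$,

$$\langle u,\mathrm i[P,R_\sigma]u\rangle=-Q(R_{-\sigma}u,R_\sigma u)+O(\sigma^{-2})Q_0(u).$$

Writing $R_\sigma u=(B-\mathrm i\sigma)R_\sigma^2u$ and using $\partial_\sigma R_\sigma=\mathrm iR_\sigma^2$, we find

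$$-Q(R_{-\sigma}u,R_\sigma u)=\mathrm i\partial_\sigma Q(u,R_\sigma u)+D(R_{-\sigma}u,R_\sigma^2u).$$

We take real parts and integrate over $\sigma\ge v$. The operator

$$\int_v^{v'}\operatorname{Re}R_\sigma\,\mathrm d\sigma=\arctan(B/v)-\arctan(B/v')$$

has norm at most $\pi/2$. Letting $v'\to\infty$ gives

$$\operatorname{Im}Q(u,R_vu)\le C\mathcal N(u)^2+\gamma\int_v^\infty\|R_{-\sigma}u\|_Q\|R_\sigma^2u\|_Q\,\mathrm d\sigma.$$

Since $u=(B-\mathrm iv)R_vu$, the left side is at least $(v-\gamma/2)\|R_vu\|_Q^2$.

The resolvent identity and (4.4) give $\|R_{\pm\sigma}u\|_Q\le5\|R_vu\|_Q$ for $\sigma\ge v$. So the range $\sigma\le R^2$ contributes at most $100\gamma\log R\,\|R_vu\|_Q^2$, which is absorbed on the left. The range $\sigma\ge R^2$ contributes at most $4\gamma R^{-4}\|u\|_Q^2\le CQ_0(u)$, because $Q\le CR^2Q_0$. This proves (4.5). The same bound holds for $\phi$.

**III. Summation over speeds.** Let $\chi=1_{\operatorname{supp}J}$. By Lemma 3.2 2),

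$$|\langle f,Zf'\rangle|\le C\min\big(\|\chi f\|\|f'\|_Q,\ \|f\|_Q\|\chi f'\|\big),\qquad\|\chi Bf\|\le C\|f\|_Q.$$

Put $A_v=-\mathrm ivR_v=1-BR_v$ and $I(v)=\langle A_v\phi,ZA_vu\rangle$. Since $\partial_vA_v=-\mathrm iBR_v^2$, the bounds (4.4) and (4.5) yield

$$|I'(v)|\le C\|R_v\phi\|_Q\|R_vu\|_Q\le Cv^{-1}\mathcal N(\phi)\mathcal N(u),\qquad v_0\le v\le R^2.$$

At the endpoints we have

$$|I(v_0)|\le Cv_0\|\phi\|\|R_{v_0}u\|_Q\le Cv_0^{1/2}\mathcal N(\phi)\mathcal N(u),$$

$$|\langle\phi,Zu\rangle-I(R^2)|\le CR^{-2}\|\phi\|_Q\|u\|_Q\le C\mathcal N(\phi)\mathcal N(u).$$

As $v_0\le C\mathcal L(R)^3$, these three estimates give (4.3). ∎

## 5. Smoothness bounds at all energies

In this section $W=W(t,y)$ satisfies $\sup_t\|W(t,\cdot)\|_{L^d(\mathbb R^d)}\le1$. For a surjective linear map $\ell:\mathbf X\to\mathbb R^d$, Sobolev's inequality and (4.1) give

$$S_\tau(W(t,\ell x),T)\le C\tau^{1/2}.\tag{5.1}$$

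We improve this as follows.

**Theorem 5.1.** *Let $T$ be of type $a$ and $\rho\ge1$. Then*

$$S_{\rho^\theta}(w,T)\le C\rho^\kappa\mathcal L(\rho)^{5n_a+1}$$

*in each of the following cases.*

*(A) $w=W(t,\ell x)$, where $\ell$ is a fixed linear map with $\ell\mathbf X_a=\mathbb R^d$.*

*(B) $w=W(t,x^b)1_{\{|x^b|\ge\rho\}}$, where $b$ is any pair.*

We call $g(x^b)$ a *tail at $\rho$* if

$$|g|\le C\mathcal L(\rho)^{-5N}1_{\{|x^b|\ge\rho\}}\big(\rho^{-\theta/2}+\rho^{-\kappa}W(x^b)\big),\qquad\|W\|_d\le1.$$

By Condition 2.1, $|V_b|^{1/2}1_{\{|x^b|\ge\rho\}}$ is such a function. Since $n_a\le N-1$, case (B) and (4.1) imply

$$S_{\rho^\theta}(g,T)\le C\mathcal L(\rho)^{-4}\qquad\text{for every tail }g\text{ at }\rho.\tag{5.2}$$

### 5.1. The outer region

For $T$ of type $a$ and $e<a$, let $T_e$ be obtained by dropping the pairs $b\not\le e$.

**Lemma 5.2.** *There is $\delta\in(0,1)$ with the following property. Let $T$ be of type $a\ne a_{\min}$ and range $\delta\rho$, and let $1\le\tau\le\rho^2$. Then for every $w$,*

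$$S_\tau(w1_{\{|x^a|\ge\rho\}},T)\le C\mathcal L(\rho)^4\max_{e<a}S_\tau(w,T_e).$$

*Proof.* Take the $J_e$ of Lemma 3.2 for $\Sigma=\{1\le|z|\le2\}$. By Lemma 3.1 i),

$$1_{\{|x^a|\ge\rho\}}\le\sum_{e<a}\Big(q_e(x^a/\rho^2)+\sum_RJ_e(x^a/R)\Big),$$

where $R$ runs over the $O(\mathcal L(\rho))$ numbers $2^k\rho\le C_1\rho^2$, $k\ge0$. Let $\zeta$ be one of these cutoffs, with index $e$. For small $\delta$ we have $(T-T_e)\zeta=0$.

Let $s\le\tau$ and $u\in\operatorname{ran}F_s(T)$, with $\|u\|=s^{1/2}$. Then

$$(T_e+D_t-\mathrm i/s)\zeta u=f+[p^2,\zeta]u,\qquad\|f\|\le Cs^{-1/2}.$$

Apply Lemma 4.1 1) to $T_e$, with parameter $s$. The contribution of $f$ to the parenthesis there is $O(1)$. If $\zeta=q_e(x^a/\rho^2)$, the same is true of the commutator term, whose norm is at most $C\rho^{-2}s^{1/2}\le Cs^{-1/2}$.

If $\zeta=J_e(x^a/R)$, then $\|[p^2,\zeta]u\|_{H^{-1}}\le CR^{-1}s^{1/2}\le C$, and Proposition 4.2 gives

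$$s_j^{1/2}\|F_{s_j}(T_e)[p^2,\zeta]u\|\le C\mathcal L(\rho)^2.$$

In all cases $\|w\zeta u\|\le C\mathcal L(\rho)^3S_\tau(w,T_e)$. Summing over the cutoffs finishes the proof. ∎

### 5.2. The inner region

Let $\mathcal Y_k$ be the space with norm $\big\|\,\|f\|_{L^2(\{\ell x=y\})}\big\|_{L^k_y(\mathbb R^d)}$.

**Lemma 5.3.** *Let $T$ be of type $a$, let $\ell\mathbf X_a=\mathbb R^d$, and put $w=W(t,\ell x)1_{\{|x^a|<\rho\}}$. Then*

$$\|w\,\mathrm e^{-\mathrm i\sigma P}w^*\|\le C|\sigma|^{-1}(1+\rho^2/|\sigma|).$$

*Proof.* Let $Y$ be the orthogonal complement of $\ker\ell\cap\mathbf X_a$ in $\mathbf X_a$, and identify $\mathbb R^d$ with $Y$ through $\ell$. Then $\ell x=y+\xi$, where $y$ is the $Y$-component of $x$ and $\xi$ is a linear function of $x^a$. With $\chi=1_{\{|x^a|<\rho\}}$ we have

$$\chi\mathrm e^{-\mathrm i\sigma T}\chi=\mathrm e^{\mathrm i\sigma\Delta_y}\otimes U,$$

where $U$ is a contraction on $L^2(Y^\perp)$, localized on both sides to $|\xi|\le C\rho$.

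Use $\ell x$ in place of $y$ as a coordinate. Our operator becomes convolution with the operator-valued kernel

$$k(v)=(4\pi\mathrm i\sigma)^{-d/2}\,\mathrm e^{\mathrm i|v-\xi|^2/4\sigma}\,\widetilde U\,\mathrm e^{\mathrm i(|\xi|^2+2v\cdot\xi)/4\sigma},\qquad\widetilde U=\sum_\beta\frac{(-\mathrm i/2\sigma)^{|\beta|}}{\beta!}\,\xi^\beta U\xi^\beta .$$

Thus $\widetilde U$ arises by multiplying the kernel of $U$ by $\mathrm e^{-\mathrm i\xi\cdot\xi'/2\sigma}$. The formula is immediate for finite rank $U$ and extends by strong limits.

Cover $\{|\xi'|\le C\rho\}$ by $n\le C(1+\rho^2/|\sigma|)^d$ disjoint cubes of side $|\sigma|/\rho$. On a cube with center $\xi_0$, factor out the unitary $\mathrm e^{-\mathrm i\xi\cdot\xi_0/2\sigma}$ and expand in powers of $\xi\cdot(\xi'-\xi_0)/\sigma$. This shows that the restriction of $\widetilde U$ to each cube has norm at most $C$. Hence $\|\widetilde U\|\le Cn^{1/2}$, and

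$$\|\chi\mathrm e^{-\mathrm i\sigma T}\chi\|_{\mathcal Y_1\to\mathcal Y_\infty}\le C\big(|\sigma|^{-1}(1+\rho^2/|\sigma|)\big)^{d/2}.$$

Interpolation with the $L^2$ bound gives the asserted size from $\mathcal Y_{2d/(d+2)}$ to $\mathcal Y_{2d/(d-2)}$. Time translations are bounded on $L^2(\mathbb R;\mathcal Y_{2d/(d+2)})$, and so is $\Pi$, by the vector-valued M. Riesz theorem [BCP]. Hölder's inequality finishes the proof. ∎

### 5.3. Proof of Theorem 5.1

We use induction on $n_a$. For $b\not\le a$, case (B) follows from (A) and (2.1). For $a=a_{\min}$ only Step III is needed, and its outer part vanishes.

**I. Case (B) for $b\le a$.** Write $w_\rho=W(t,x^b)1_{\{|x^b|\ge\rho\}}$. Since $|x^b|\le|x^a|$, Lemma 5.2 and the induction hypothesis give

$$S_{\rho^\theta}(w_\rho,T)\le C\rho^\kappa\mathcal L(\rho)^{5n_a}\qquad\text{if }T\text{ has range }\delta\rho.\tag{5.3}$$

To remove the restriction on the range, let $\rho_0$ be large and put

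$$\rho_k=\delta^{-k}\rho_0,\qquad\tau_k=\min(\delta^{-3k},\rho_k^\theta).$$

We claim that for all $T$ of type $a$, all $b\le a$ and all $W$,

$$S_{\tau_k}(w_{\rho_k},T)\le C_2\,\rho_k^\kappa\mathcal L(\rho_k)^{5n_a}.\tag{5.4}$$

We choose $C_2$ larger than the constant in (5.1), and larger than the product of the constants in (5.3) and Lemma 4.1 3). This choice does not depend on $\rho_0$. Since $\tau_0=1$, the claim holds for $k=0$.

Assume (5.4) for some $k$. Let $T^\flat$ be $T$ with its potentials cut off at radius $\rho_k=\delta\rho_{k+1}$. Then $|T-T^\flat|\le g^2$, where $g$ is a sum of tails at $\rho_k$ for pairs $b\le a$. Apply (5.4) to $T^\flat$, and use (4.1) and $\tau_{k+1}\le\delta^{-3}\tau_k$. We obtain

$$\mathcal L(\tau_{k+1})S_{\tau_{k+1}}(g,T^\flat)^2\le C(1+C_2)^2\mathcal L(\rho_k)^{1+10n_a-10N}.$$

The exponent is at most $-9$, so this is at most $c_0$ for all $k$ if $\rho_0$ is large. Lemma 4.1 3) and (5.3) now give (5.4) for $k+1$.

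For large $k$ we have $\tau_k=\rho_k^\theta$. Intermediate values of $\rho$ are covered by monotonicity and (4.1), and bounded values by (5.1). This proves (B), and hence (5.2), for $b\le a$.

**II. The outer part of (A).** Let $w=W(t,\ell x)$, and cut off the potentials at radius $\delta\rho$. By (5.2) and (4.1), the removed tails satisfy the hypothesis of Lemma 4.1 3) with $\tau=\rho^\theta$ when $\rho$ is large. Lemma 5.2 and the induction hypothesis then give

$$S_{\rho^\theta}(w1_{\{|x^a|\ge\rho\}},T)\le C\rho^\kappa\mathcal L(\rho)^{5n_a}.\tag{5.5}$$

For bounded $\rho$ this follows from (5.1).

**III. Case (A).** Put $S=S_{\rho^\theta}(w,T)$, which is finite by (5.1). Choose $\varphi\in C_c^\infty(-\frac12,\frac12)$ whose Fourier transform is nonnegative and at least $1$ on $[-1,1]$. For $1\le s\le\rho^\theta$,

$$sF_s\le\int\varphi(t'/s)\,\mathrm e^{-\mathrm it'P}\,\mathrm dt'=\sum_{\sigma}G_\sigma .$$

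Here we inserted a smooth dyadic partition of unity in $t'$. The index $\sigma$ runs over the powers of two in $[1,s]$. The piece $G_1$ comes from $|t'|\le2$, and the other pieces come from $\sigma/2\le|t'|\le2\sigma$.

Each $G_\sigma$ is a function of $P$ bounded by $C\sigma^{-1}|P-\mathrm i/\sigma|^{-2}$. Lemma 4.1 2) therefore gives

$$\|w_1G_\sigma w_2^*\|\le CS_\sigma(w_1,T)S_\sigma(w_2,T).\tag{5.6}$$

In particular $\|wG_1w^*\|\le C$.

For $\sigma\ge2$ split $w=w_{\rm in}+w_{\rm out}$ at $|x^a|=\sigma^{1/\theta}$. Lemma 5.3 gives

$$\|w_{\rm in}G_\sigma w_{\rm in}^*\|\le C(1+\sigma^{2/\theta-1})\le C\rho^{2\kappa}.$$

By (5.5) and (5.6), each of the other three terms is at most $CS\rho^\kappa\mathcal L(\rho)^{5n_a}$. Summing over $\sigma$ and taking the supremum over $s$, we get

$$S^2\le C\mathcal L(\rho)\big(\rho^{2\kappa}+S\rho^\kappa\mathcal L(\rho)^{5n_a}\big).$$

This implies (A). ∎

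*Proof of Theorem 1.2.* Apply (A) with $T=\widetilde H$, $\theta=2$, $\ell x=x_j$, and $E+1$ in place of $E$. The first estimate follows from (4.2) by taking the supremum over $W$. The second follows from Lemma 4.1 2) for time-independent weights, since $P$ is the direct integral of $\widetilde H-\lambda$ and the weighted resolvent is continuous in $\lambda$. ∎

## 6. Propagation estimates and existence of $\Omega_\alpha^\pm$

From now on we fix $a\ne a_{\min}$ and work on $L^2(\mathbf X^a)$. We write $x,p$ for the variables there, and all decompositions and pairs are $\le a$. Put $H=H^a$ and $H_e=H^e+p_e^2$, so that $H_a=H$. By complex conjugation it suffices to treat $t\to+\infty$.

A vector has *energy at most $E$* for $H_e$ if it belongs to $\operatorname{ran}1_{[-E,E]}(H_e)$. Constants may depend on $E$.

### 6.1. Integrability of the tails

Define

$$\mathcal E_\rho(u)^2=\sum_b\int_{|x^b|\ge\rho}|V_b|\,(|u|^2+|\nabla u|^2)\,\mathrm dx .$$

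**Lemma 6.1.** *Let $\psi$ have energy at most $E$ for $H_e$, $e\le a$. For every $\rho>0$ and every interval $I$,*

$$\int_I\mathcal E_\rho(\mathrm e^{-\mathrm itH_e}\psi)^2\,\mathrm dt\le C\mathcal L(\rho)^{-8}(1+|I|/\rho)\|\psi\|^2.$$

*Proof.* Since $\mathcal E_\rho(u)\le C\|u\|_{H^2}$, we may take $\rho$ large. Tensor $\psi$ with a unit vector in $L^2(\mathbf X_a)$ of bounded momentum. Then (4.2) and (5.2), used on intervals of length $\rho\le\rho^\theta$, give the stated bound for $\int_I\|g\,\mathrm e^{-\mathrm itH_e}\psi\|^2\,\mathrm dt$ whenever $g$ is a tail at $\rho$.

It remains to treat the gradient. Let $\Delta$ be a unit cube in $\mathbf X^b$, let $\Delta^*$ be its triple, and let $\chi(x^b)$ be a smooth cutoff between them. Sobolev's inequality in $x^b$ and the local elliptic estimate give

$$\|g1_\Delta\nabla u\|\le C\|g\|_{L^d(\Delta)}\|\chi u\|_{H^2}\le C\|g\|_{L^d(\Delta)}\big(\|1_{\Delta^*}H_eu\|+\|1_{\Delta^*}u\|\big).$$

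The constants are uniform because the potential is infinitesimally $p^2$-bounded. Summing over a tiling by such cubes, we get

$$\|g\nabla u\|\le C(\|\tilde gH_eu\|+\|\tilde gu\|),\qquad\tilde g(y)=\|g\|_{L^d(\{|y'-y|\le2\sqrt d\})}.$$

By Fubini's theorem $\tilde g$ is a tail at $\rho/2$. We apply the first part to $\psi$ and $H_e\psi$. ∎

### 6.2. Graf's observables

For a function $F$ on $\mathbf X^a$ put $y=x/t$ and

$$\Phi_F(t)=(\partial_t+\mathrm i[p^2,\cdot])\big(tF(y)\big)=F(y)-y\cdot\nabla F(y)+\nabla F(y)\cdot p+p\cdot\nabla F(y).$$

A direct computation gives

$$(\partial_t+\mathrm i[p^2,\cdot])\Phi_F=t^{-1}(2p-y)\cdot\nabla^2F(y)(2p-y)-t^{-3}(\Delta^2F)(y).\tag{6.1}$$

For a real vector field $\omega$ we also have, as a form on $H^2$,

$$\langle\phi,\mathrm i[V_b,\omega\cdot p+p\cdot\omega]\psi\rangle=2\int V_b\,\nabla^b\cdot(\omega^b\bar\phi\psi)\,\mathrm dx.\tag{6.2}$$

**Proposition 6.2.** *Let $e<a$ and let $J$ be $e$-flat. Let $\psi$ and $\phi$ have bounded energy for $H$ and $H_e$, respectively. Then $\mathrm e^{\mathrm itH_e}\Phi_J(t)\mathrm e^{-\mathrm itH}\psi$ and $\mathrm e^{\mathrm itH}\Phi_J(t)\mathrm e^{-\mathrm itH_e}\phi$ converge as $t\to\infty$.*

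*Proof.* Choose $\varepsilon$ as in Lemma 3.2 2), and let $\delta>0$ be small. For an orbit $\psi(t)$ of energy at most $E$ under $H$ or $H_e$, put

$$\mathcal G_\psi(t)=t^{-1}\|h_\varepsilon(y)^{1/2}(2p-y)\psi(t)\|^2+\mathcal E_{\delta t}(\psi(t))^2+t^{-3}\|\psi\|^2.$$

We claim that $\int_1^\infty\mathcal G_\psi\,\mathrm dt\le C\|\psi\|^2$.

For the middle term this follows from Lemma 6.1 on dyadic intervals. For the first term we differentiate $\langle\psi(t),\Phi_{r_\varepsilon}\psi(t)\rangle$, which is bounded by Lemma 3.1 iii) and iv). By Lemma 3.1 ii) and (6.2), the potentials contribute at most $C\mathcal E_{\delta t}(\psi(t))^2$. The claim then follows from (6.1).

Now let $\psi(t)$ and $\phi(t)$ evolve under $H$ and $H_e$, respectively. Then

$$\Big|\frac{\mathrm d}{\mathrm dt}\langle\phi(t),\Phi_J\psi(t)\rangle\Big|\le C\mathcal G_\phi(t)^{1/2}\mathcal G_\psi(t)^{1/2}.$$

Indeed, the kinetic terms are controlled by (6.1) and Lemma 3.2 2), and the pairs $b\le e$ by (6.2). A pair $b\not\le e$ contributes $\langle\Phi_J\phi(t),V_b\psi(t)\rangle$, and $\Phi_J$ is supported in $|x^b|\ge\delta t$.

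Take the supremum over normalized $\phi$ of energy at most $E'$. The Cauchy criterion shows that $1_{[-E',E']}(H_e)\mathrm e^{\mathrm itH_e}\Phi_J\psi(t)$ converges. Since $\Phi_J\psi(t)$ is bounded in $H^1$, we can let $E'\to\infty$. The other limit is obtained in the same way. ∎

**Corollary 6.3.** *The wave operators $\Omega^+_\alpha$ exist.*

*Proof.* Let $\alpha=(e,\lambda^\alpha,u^\alpha)$. By density we may assume that $\hat\varphi$ is smooth, with compact support avoiding $\{\xi^b=0\}$ for all $b\not\le e$. By Lemma 3.2 1) there is an $e$-flat $J$ equal to $1$ on a neighbourhood $\mathcal U$ of $2\operatorname{supp}\hat\varphi$.

Put $\phi(t)=\mathrm e^{-\mathrm itH_e}(u^\alpha\otimes\varphi)$. By non-stationary phase and $u^\alpha\in H^2$, the $H^1$ norm of $\phi(t)$ over $\{x/t\notin\mathcal U\}$ tends to zero. Hence $(1-\Phi_J)\phi(t)\to0$, and Proposition 6.2 applies. ∎

As usual, the ranges are mutually orthogonal reducing subspaces contained in $\mathcal H_{\rm ac}(H)$; see [RS, Theorem XI.36].

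## 7. States of zero velocity and completeness

Write $\psi(t)=\mathrm e^{-\mathrm itH}\psi$. We call $\psi$ *slow* if $\|1_{\{|x|>\varepsilon t\}}\psi(t)\|\to0$ for every $\varepsilon>0$.

### 7.1. A virial bound

The inter-cluster kinetic energy at scale $\rho$ is

$$\mathcal D_\rho(u)=\sum_e\int q_e(x/\rho)|p_eu|^2\,\mathrm dx .$$

**Lemma 7.1.** *If $\psi$ is slow, normalized and of energy at most $E$, then for $\rho\ge1$*

$$\limsup_{\tau\to\infty}\frac1\tau\int_0^\tau\mathcal D_\rho(\psi(t))\,\mathrm dt\le C\mathcal L(\rho)^{-7},$$

*with $C$ independent of $\psi$ and $\rho$.*

*Proof.* Fix $\varepsilon\in(0,1)$. For large $\tau$ take $K=\varepsilon\tau/\rho$ in Lemma 3.1 and put $f(x)=\rho^2Kr(x/\rho)$. This function is convex, with

$$|\nabla f|\le\varepsilon\tau,\qquad|\nabla^2f|\le C,\qquad|\Delta^2f|\le C\rho^{-2}.$$

For $|x|\le\varepsilon\tau$ we have $\nabla^2f\ge c\sum_eq_e(x/\rho)\pi_e$. Since $\nabla^bf$ vanishes for $|x^b|<\rho$,

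$$|\nabla^bf|+|\nabla^b\cdot\nabla^bf|\le C\min(|x^b|,\tau)\,1_{\{|x^b|\ge\rho\}}.$$

We integrate the derivative of $\langle\psi(t),\mathrm i[p^2,f]\psi(t)\rangle$ over $[0,\tau]$. The boundary terms are $O(\varepsilon\tau)$. By (6.2) and Lemma 6.1, the potentials contribute at most

$$C\sum_{k\ge0}\min(2^k\rho,\tau)\,\mathcal L(2^k\rho)^{-8}\Big(1+\frac{\tau}{2^k\rho}\Big)\le C\tau\mathcal L(\rho)^{-7}.$$

So the part of $\mathcal D_\rho$ coming from $|x|\le\varepsilon\tau$ has time average at most $C(\varepsilon+\mathcal L(\rho)^{-7})$.

Slowness implies $\sup_{0\le t\le\tau}\|1_{\{|x|>\varepsilon\tau/2\}}\psi(t)\|\to0$. As $\psi(t)$ is bounded in $H^2$, the remaining part of $\mathcal D_\rho$ tends to zero uniformly on $[0,\tau]$. Finally let $\varepsilon\to0$. ∎

**Lemma 7.2.** *Let $\psi_n$ be normalized slow vectors whose spectral supports shrink to a point $\lambda$. Then $\lambda$ is an eigenvalue of $H^e$ for some $e\le a$. If the $\psi_n$ are orthonormal eigenvectors of $H$, we can take $e<a$.*

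*Proof.* By Lemma 7.1 there are times $t_n$ such that $u_n=\psi_n(t_n)$ satisfies $\sum_{k\le n}\mathcal D_{2^k}(u_n)\le C$. The $u_n$ are bounded in $H^2$, and $(H-\lambda)u_n\to0$.

Pass to a subsequence along which $\mathcal D_{2^k}(u_n)$ and $\|1_{\{|x^b|\le2^k\}}u_n\|$ converge for all $k$ and $b$. Below $\rho=2^k$, and $o(1)$ denotes a quantity which vanishes when we first take $\limsup_n$ and then let $k\to\infty$. Thus $\mathcal D_\rho(u_n)=o(1)$. The second family of limits is increasing and bounded in $k$. So for any $\varepsilon>0$ there is $\rho_1$ with

$$\limsup_n\|1_{\{\rho_1<|x^b|\le\rho'\}}u_n\|\le\varepsilon\qquad\text{for all }b\text{ and all }\rho'.\tag{7.1}$$

Let $v_e=q_e(x/\rho)u_n$. Relative compactness of the $V_b$ and Lemma 3.1 i) give $\|(H_e-\lambda)v_e\|=o(1)$. Also $\|p_ev_e\|\le\mathcal D_\rho(u_n)^{1/2}+C/\rho=o(1)$. Hence $v'_e=\langle p_e\rangle^{-1}v_e$ satisfies

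$$\|v_e-v_e'\|+\|(H^e-\lambda)v_e'\|=o(1).\tag{7.2}$$

Put $\chi_e=\prod_{b\le e}1_{\{|x^b|\le\rho_1\}}$. By (2.1) this is a compactly supported function of $x^e$. If $\lambda$ is not an eigenvalue of $H^e$, local compactness gives

$$\|\chi_e1_{[\lambda-\delta,\lambda+\delta]}(H^e)\|\to0\qquad\text{as }\delta\to0,$$

and then (7.2) yields $\|\chi_ev_e\|=o(1)$. If the $\psi_n$ are orthonormal eigenvectors, then $u_n\to0$ weakly, and $\|\chi_av_a\|=o(1)$ holds without any assumption on $\lambda$.

On the other hand, $|x^b|\le C_1\rho$ on $\operatorname{supp}v_e$ for $b\le e$. So (7.1) gives $\limsup_n\|(1-\chi_e)v_e\|\le C\varepsilon$.

If either conclusion of the lemma failed, we would get $1\le\sum_e\|v_e\|\le C\varepsilon+o(1)$. This is impossible for small $\varepsilon$. ∎

### 7.2. Conclusion of the proof of Theorem 2.2

Eigenvectors are slow. By Lemma 7.2, the eigenvalues of each $H^a$, counted with multiplicity, accumulate only at its thresholds. Applying this to all $e<a$ shows that the countable set of thresholds is closed.

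We prove completeness by induction on $n_a$, the case $a_{\min}$ being trivial. Let $\mathcal M$ be the orthogonal complement of $\mathcal H_{\rm pp}(H)$ and all the ranges of the $\Omega_\alpha^+$. This subspace reduces $H$.

**I. Every $\psi\in\mathcal M$ of bounded energy is slow.** Let $J$ be $e$-flat with $e<a$. By Proposition 6.2 there is $\psi_e$ such that

$$\Phi_J(t)\psi(t)-\mathrm e^{-\mathrm itH_e}\psi_e\to0.$$

By completeness for $H^e$, the second term is approximated arbitrarily well at large times by finite sums of channel evolutions. By Corollary 6.3 each of these is asymptotic to an orbit of $H$ orthogonal to $\mathcal M$. Consequently

$$\frac{\mathrm d}{\mathrm dt}\Big(t\langle\psi(t),J(x/t)\psi(t)\rangle\Big)=\langle\psi(t),\Phi_J\psi(t)\rangle\to0,$$

and therefore $\langle\psi(t),J(x/t)\psi(t)\rangle\to0$. By Lemma 3.2 1), the probability that $x/t$ lies in a given compact subset of $\mathbf X^a\setminus\{0\}$ tends to zero.

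To control large velocities, let $\chi\ge0$ be smooth, equal to $0$ near the origin and to $1$ outside the unit ball. The expectation of $\chi(x/R)$ has time derivative $O(1/R)$. It follows that $\limsup_t\|1_{\{|x|>Kt\}}\psi(t)\|^2\le C/K$. Hence $\psi$ is slow.

**II. $\mathcal M=\{0\}$.** Otherwise the spectrum of $H|_{\mathcal M}$ is uncountable, since this operator has no eigenvalues. Choose a point $\lambda$ in it which is not an eigenvalue of any $H^e$, $e\le a$. There are normalized vectors $\psi_n\in\mathcal M$ with spectral support in $[\lambda-1/n,\lambda+1/n]$. They are slow by Step I, which contradicts Lemma 7.2. ∎
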